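\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\F{\mathbf{F}}
\def\NL{\mathbf{B}}
\def\PH{\mathbf{\Phi}}
\def\y{\mathbf{y}}
\def\e{\mathbf{e}}
\def\db{\,\bar d}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{\bf Compressed Sensing for the Nonlinear Calder\'on Problem and Related Inverse Scattering Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sparsity greatly reduces the number of measurements needed in linear inverse problems. Alberti and Santacesaria asked whether it does so for nonlinear problems such as Calder\'on's, in which a coefficient of a partial differential equation is to be found from exterior data.

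We answer this question in three dimensions. A bounded potential that is $s$-sparse in the voxel or Haar basis of dimension $N$ can be recovered from $O(s\log^5N)$ scalar measurements by Iterative Hard Thresholding, started at zero. The data are fully nonlinear and the bound on the potential is arbitrary. For inverse scattering, a single wavenumber of order $N^{1/3}$ suffices, which is the diffraction limit. For the Gel'fand--Calder\'on problem with complex geometrical optics data, noise is amplified by $\exp(CN^{1/3})$. We show that this exponent is optimal for $s\ge N^{1/3}$, even with complete data.

In a second part we use ordinary boundary voltages, drawn in advance, and also treat discontinuous conductivities. Here $2s+1$ scalar measurements give Lipschitz stability, and $3s$ measurements give the constant $L$ of the complete data up to a factor polynomial in $N\log L$.
\end{abstract}

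\section{Introduction}

A vector $x\in\R^N$ with at most $s$ non-zero entries can be computed from $m\ll N$ noisy linear observations
\[
\y=\F x+\e .
\]
The usual sufficient condition is the \emph{Restricted Isometry Property} (RIP) \cite{CT}, which asks that
\[
(1-\delta)\|x\|^2\le\|\F x\|^2\le(1+\delta)\|x\|^2
\]
for all sufficiently sparse $x$. When $\delta$ is small, Iterative Hard Thresholding (IHT) converges linearly to within the noise level \cite{BD}.

Blumensath \cite{B} observed that the observations need not be linear. Suppose that a linearisation has the RIP, and that the linearisation error between two signals is at most a small multiple of their distance. This error can then be treated as noise that shrinks as the iterates improve. We apply this idea to a class of problems not considered in \cite{B}.

\emph{Calder\'on's problem} asks for the conductivity $\gamma$ in $\nabla\cdot(\gamma\nabla u)=0$, given the Dirichlet-to-Neumann map $\Lambda$, which sends boundary voltages to boundary currents. The \emph{Gel'fand--Calder\'on problem} asks in the same way for the potential $q$ in $(-\Delta+q)u=0$. \emph{Inverse scattering} asks for $q$ given the far fields of scattered plane waves. The classical uniqueness and reconstruction theorems \cite{SU,Na,No} use infinitely many measurements.

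If the coefficient is constant on each of $N$ known cells, then it is a Lipschitz function of $\Lambda$ \cite{AV,BdH}. For potentials in three dimensions, the constant was placed between $\exp(cN^{1/5})$ and $\exp(CN^{4/7})$ in \cite{BdH}. Alberti and Santacesaria \cite{AS1} proved that finitely many complex geometrical optics (CGO) measurements suffice, and gave a globally convergent algorithm. They wrote the data as the Fourier transform plus a contraction, as we shall do. Their method needs at least $N$ measurements and has a stability constant of at best $\exp(CN^{1/2+\epsilon})$. Finitely many voltages chosen independently of the unknown are treated in \cite{Ha,AS2,AS3}.

Whether Compressed Sensing can reduce the number of measurements is posed as an open problem in \cite{AS2} and \cite{AS3}. A theory exists for the linearised Gel'fand--Calder\'on problem \cite{AS4} and for other linear problems \cite{AFST}. The nonlinear scattering results of \cite{Fa,GLS}, the second of which also uses IHT, rest on coherence estimates, which cannot certify recovery from fewer than order $s^2$ data when $m\ll N$.

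We prove the following in three dimensions.
\begin{itemize}
\item IHT recovers every bounded $s$-sparse potential from $O(s\log^5N)$ scalar scattering or CGO measurements, at a frequency $\tau$ of order $N^{1/3}$ (Theorem \ref{thm:1}).
\item The Lipschitz constant for potentials on $N$ voxels is $\exp(\Theta(N^{1/3}))$ (Corollary \ref{cor:stab} and Lemma \ref{lem:lower}).
\item For potentials and for conductivities, $3s$ scalar measurements with random voltages are almost as stable as the whole of $\Lambda$ (Theorem \ref{thm:2}).
\end{itemize}
The main difficulty is the size of $\tau$. The nonlinear part of one measurement is $O(1/\tau)$, whereas a typical Fourier coefficient has size $N^{-1/2}$. Estimating the measurements one at a time therefore requires $\tau\gtrsim N^{1/2}$. We show instead that the nonlinear part satisfies an upper restricted isometry bound of its own.

The closest recent work is \cite{APSS}, on analytic inverse problems with finitely many random measurements. Uniqueness from a dimension count belongs to that line of work and to algebraic Compressed Sensing \cite{BGMV}, and we do not claim it. The point of Theorem \ref{thm:2} is its quantitative stability constant.

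\section{Compressed Sensing of a Potential}

Let $\Omega$ be the unit ball of $\R^3$ and let $K=[-\frac12,\frac12]^3\subset\Omega$. Fix $R>1$. The letters $C,c$ denote positive constants that depend only on $R$. For functions on $\R^3$, $\|\cdot\|$ is the $L^2$ norm. We write $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$ and $\db\xi=(2\pi)^{-3}d\xi$.

\subsection{The Constraint Set}

Let $n\ge2$ be a power of two and divide $K$ into $N=n^3$ equal voxels. Let $\W$ be the space of real functions that are constant on each voxel and vanish outside $K$. We measure sparsity in one of two orthonormal bases $(\psi_\lambda)$ of $\W$: the normalised voxel indicators, or the Haar wavelets on dyadic cubes together with $1_K$. Each basis consists of translates of $J$ functions $\phi_1,\dots,\phi_J$, where
\[
J=1\quad\text{(voxels)},\qquad J=1+7\log_2n\quad\text{(Haar)}.
\]
Hence $|\hat\psi_\lambda|^2\le\Psi:=\sum_j|\hat\phi_j|^2$ for every $\lambda$, and $\int\Psi\db\xi=J$.

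Let $\B$ be the set of all real potentials supported in $K$ with $\|q\|_\infty\le R$. For $1\le s\le N$, the constraint set is
\[
\A=\{q\in\B\cap\W:\ q\text{ is $s$-sparse}\}.
\]
Let $H_s$ keep the $s$ coefficients of largest modulus, and let $[f]$ denote $f$ clipped pointwise to $[-R,R]$.

If $f$ is $s$-sparse, then $[f]$ is $Js$-sparse. This is clear for voxels. In the Haar case, at most $s\log_2n$ dyadic cubes contain the support of a wavelet that occurs in $f$. On every other dyadic cube $f$ is constant, and so is $[f]$.

\subsection{The Measurements}

Let $\tau\ge\rho\ge n$. An experiment is labelled by $\omega=(k,\alpha)$, where $k\in\R^3$, $0<|k|\le\rho$, and $\alpha$ is a unit vector orthogonal to $k$. The measure $d\omega$ is $\db k$ times the uniform probability measure on the circle of admissible $\alpha$. Define
\[
\beta,\beta'=-\frac{k}{2\tau}\pm\sqrt{1-\frac{|k|^2}{4\tau^2}}\ \frac{k\times\alpha}{|k|}.
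\]
These are unit vectors orthogonal to $\alpha$, and $\tau(\beta+\beta')=-k$. The two problems differ only in a vector $\zeta$ and a fundamental solution $E$:
\[
\begin{array}{lll}
\text{scattering:}&\zeta=i\tau\beta,&E(x)=e^{i\tau|x|}/(4\pi|x|),\\[2mm]
\text{Gel'fand--Calder\'on:}&\zeta=\tau(\alpha+i\beta),&\displaystyle E(x)=e^{\zeta\cdot x}\int\frac{e^{i\xi\cdot x}\db\xi}{|\xi|^2-2i\zeta\cdot\xi}.
\end{array}
\]
The last integral is an inverse Fourier transform of a tempered distribution, and defines Faddeev's fundamental solution of $-\Delta$. Put $\zeta'=-\zeta-ik$. In both problems the experiment returns the number
\begin{equation}\label{eq:t}
t_\omega(q)=\int e^{\zeta'\cdot x}qu\,dx,\qquad\text{where}\quad u=e^{\zeta\cdot x}-E*(qu).
\end{equation}
By Lemma \ref{lem:green} below, $u$ exists and is unique for $q\in\B$ and $\tau\ge C$.

In scattering, $-t_\omega/4\pi$ is the far field in direction $-\beta'$ produced by the plane wave with direction $\beta$ and wavenumber $\tau$.

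In the Gel'fand--Calder\'on problem, $u$ is a CGO solution, as in \cite{AS1}. By Green's formula, it is the solution of $(-\Delta+q)u=0$ in $\Omega$ selected by the boundary condition
\begin{equation}\label{eq:bc}
\int_{\partial\Omega}\big(E(x-z)\partial_\nu u(z)-u(z)\partial_{\nu(z)}E(x-z)\big)\,dS(z)=e^{\zeta\cdot x},\qquad x\in\Omega,
\end{equation}
which does not involve $q$; compare \cite{Na,No}. Since $e^{\zeta'\cdot x}$ is harmonic,
\[
t_\omega(q)=\int_{\partial\Omega}\big(e^{\zeta'\cdot x}\partial_\nu u-u\,\partial_\nu e^{\zeta'\cdot x}\big)\,dS .
\]
Thus $t_\omega(q)$ is read from a single pair of boundary voltage and current.

We draw experiments with a variable density, as in \cite{KW}, and add a term that accounts for double scattering. Let $\delta_\beta(\xi)=\big||\xi+\tau\beta|-\tau\big|$ and
\[
a_\omega(\xi)=\frac{1_{\{|\xi|\ge|k|/2\}}}{\rho^2}\left(\frac1{(1+\delta_\beta(\xi))^2}+\frac1{(1+\delta_{\beta'}(\xi))^2}\right),\qquad
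Q_\omega(f)=\int a_\omega|\hat f|^2\db\xi .
\]
Let $\omega_1,\dots,\omega_m$ be independent, with probability density
\begin{equation}\label{eq:w}
w(\omega)\ \propto\ \Psi(k)+\int a_\omega\Psi\db\xi+J\rho^{-3}
\end{equation}
with respect to $d\omega$. The observation map $\PH:\B\to\C^m$, its linearisation $\F$ at zero and the remainder $\NL$ are
\[
\PH(q)_l=\frac{t_{\omega_l}(q)}{\sqrt{m\,w(\omega_l)}},\qquad
(\F q)_l=\frac{\hat q(k_l)}{\sqrt{m\,w(\omega_l)}},\qquad \NL=\PH-\F .
\]

\subsection{The Iterative Hard Thresholding Algorithm for Potentials}

Let $\F^*:\C^m\to\W$ be the adjoint of $\F|_\W$ for the real inner products. Starting from $q^0=0$, we iterate
\begin{equation}\label{eq:iht}
q^{j+1}=H_s\Big(q^j+\F^*\big(\y-\F q^j-\NL([q^j])\big)\Big).
\end{equation}
Each step solves $m$ forward problems, and each of these is given by a geometrically convergent Neumann series.

\begin{thm}\label{thm:1}
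There are constants $C_1,C_2,C_3$, depending only on $R$, such that the following holds in both problems. Let $\rho=C_1N^{1/3}$, $\tau=C_2\rho$ and
\begin{equation}\label{eq:m}
m\ge C_3\,sJ^2\log^2(2sJ)\log N .
\end{equation}
With probability at least $1-N^{-2}$, for every $q\in\A$ and every $\e\in\C^m$, the iteration \eqref{eq:iht} with $\y=\PH(q)+\e$ satisfies
\[
\|q-q^j\|\le2^{-j}\|q\|+5\|\e\|\qquad\text{for all }j\ge0.
\]
\end{thm}

For voxels, \eqref{eq:m} reads $m\gtrsim s\log^2(2s)\log N$. We show below that $1/w\le CN$. Errors of size $\epsilon$ in the far field values therefore give $\|\e\|\le C\sqrt N\epsilon$. Errors of size $\epsilon$ in $L^2(\partial\Omega)$ in the recorded voltages and currents give $\|\e\|\le\exp(CN^{1/3})\epsilon$.

The potential need not be sparse or piecewise constant, and the modelling error is not amplified by the ill-posedness.

\begin{cor}\label{cor:comp}
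Fix $q\in\B$ and $\eta\in(0,1)$, and let $\y=\PH(q)+\e$. Under the conditions of Theorem \ref{thm:1}, with probability at least $1-\eta-N^{-2}$,
\[
\|q-q^j\|\le2^{-j}R+7\eta^{-1/2}\min_{q_\A\in\A}\|q-q_\A\|+5\|\e\|\qquad\text{for all }j\ge0 .
\]
\end{cor}

The same estimates improve the stability constant for complete data. Here $\|\Lambda\|$ is the norm of $\Lambda$ as a bilinear form on $H^{1/2}(\partial\Omega)$.

\begin{cor}\label{cor:stab}
Let $q,q'\in\B\cap\W$, and suppose that zero is not a Dirichlet eigenvalue for either potential. Then $\|q-q'\|\le\exp(CN^{1/3})\|\Lambda_q-\Lambda_{q'}\|$.
\end{cor}

\subsection{The Linearisation Error}

Fix a smooth, radial, compactly supported $\chi$ that equals one on $\{|x|\le3\}$. Let $\sigma$ be the Fourier transform of $\chi e^{-\zeta\cdot x}E$. Let $G$ and $G'$ be the Fourier multipliers with symbols $\sigma(\xi)$ and $\sigma(k-\xi)$. Note that $\delta_\beta(k-\xi)=\delta_{\beta'}(\xi)$. The first lemma collects resolvent estimates of a standard kind.

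\begin{lem}\label{lem:green}
In both problems, $|\sigma(\xi)|\le C\tau^{-1}(1+\delta_\beta(\xi))^{-1}$. Moreover
\[
\|Gf\|\le C\tau^{-1}\|f\|,\qquad\|Gf\|_{L^4}\le C\tau^{-3/4}\|f\|,
\]
and the same two bounds hold for $G'$.
\end{lem}

\begin{proof}
For scattering, put $b=|\xi+\tau\beta|$ and $H(a)=\int_0^\infty\chi(r)e^{iar}dr$. In polar coordinates,
\[
\sigma(\xi)=\frac{H(\tau+b)-H(\tau-b)}{2ib}.
\]
Integration by parts gives $|H(a)|\le C/(1+|a|)$ and $|H'(a)|\le C/a^2$. The first bound proves the claim for $b\ge\tau/2$, and the second proves it for $b<\tau/2$.

For the Gel'fand--Calder\'on problem, let $a$ and $b$ be the lengths of the components of $\xi+\tau\beta$ parallel and orthogonal to $\alpha$. Then
\[
\big||\xi|^2-2i\zeta\cdot\xi\big|^2=\big((b-\tau)^2+a^2\big)\big((b+\tau)^2+a^2\big)\ge\tau^2d(\xi)^2 ,
\]
where $d(\xi)\ge\delta_\beta(\xi)$ is the distance to the circle $\{a=0,\ b=\tau\}$. The circle has codimension two, so the integral of $1/d$ over the unit ball about $\xi$ is at most $C/(1+d(\xi))$. As $\hat\chi$ is a Schwartz function,
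\[
|\sigma(\xi)|\le\frac C\tau\sum_{z\in\mathbb Z^3}\frac{(1+|z|)^{-5}}{1+d(\xi-z)}\le\frac{C}{\tau(1+d(\xi))}.
\]

The $L^2$ bound follows. For the $L^4$ bound we use the Stein--Tomas theorem \cite{St}. After scaling, it states that
\[
\Big\|\int_{S_b}e^{ix\cdot\xi}g(\xi)\,dS(\xi)\Big\|_{L^4(\R^3)}\le Cb^{1/4}\|g\|_{L^2(S_b)}
\]
for any sphere $S_b$ of radius $b$. Decompose $\sigma\hat f$ over the spheres centred at $-\tau\beta$. The Minkowski and Cauchy--Schwarz inequalities give
\[
\|Gf\|_{L^4}\le\frac C\tau\left(\int_0^\infty\frac{b^{1/2}\,db}{(1+|b-\tau|)^2}\right)^{1/2}\|f\|\le C\tau^{-3/4}\|f\|.
\]
For $G'$, replace $\beta$ by $\beta'$.
\end{proof}

\begin{lem}\label{lem:rem}
Let $\tau\ge C$, let $q,q'\in\B$ and put $h=q-q'$. Then
\[
|t_\omega(q)-t_\omega(q')-\hat h(k)|^2\le C\frac{\rho^2}{\tau^2}\Big(Q_\omega(h)+\big(Q_\omega(q)+Q_\omega(q')+\rho^{-3}\big)\|h\|^2\Big).
\]
\end{lem}

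\begin{proof}
Write $(f,g)_k=\int e^{-ik\cdot x}fg\,dx$. For $f,g\in L^2$,
\begin{equation}\label{eq:dual}
(f,Gg)_k=\int\hat f(k-\xi)\sigma(\xi)\hat g(\xi)\db\xi=(G'f,g)_k .
\end{equation}
By Lemma \ref{lem:green}, the equations $\mu=1-G(q\mu)$ and $\mu'=1-G'(q'\mu')$ have unique solutions $\mu=1+r$ and $\mu'=1+r'$ with $r,r'\in L^2$. They satisfy $\|r\|+\|r'\|\le C/\tau$, and hence
\begin{equation}\label{eq:r}
\|r+Gq\|+\|r'+G'q'\|\le C\tau^{-2},\qquad\|r\|_{L^4}+\|r'\|_{L^4}\le C\tau^{-3/4}.
\end{equation}
On $\{|x|<2\}$ the cutoff $\chi$ has no effect, so $u=e^{\zeta\cdot x}\mu$ there. By \eqref{eq:dual},
\[
t_\omega(q)=\big(q\mu,\mu'+G'(q'\mu')\big)_k=(q\mu,\mu')_k+(1-\mu,q'\mu')_k=(h\mu,\mu')_k+(1,q'\mu')_k .
\]
Taking $q=q'$ shows that the last term is $t_\omega(q')$. Therefore
\begin{equation}\label{eq:diff}
t_\omega(q)-t_\omega(q')=(h\mu,\mu')_k .
\end{equation}
Expanding the product and using \eqref{eq:r}, we obtain
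\begin{equation}\label{eq:exp}
|t_\omega(q)-t_\omega(q')-\hat h(k)|\le|(h,Gq)_k|+|(q',Gh)_k|+C\tau^{-3/2}\|h\|.
\end{equation}

In the integral in \eqref{eq:dual}, at least one of $\xi$ and $k-\xi$ has length $|k|/2$ or more. Where $\xi$ does, we group $\sigma$ with $\hat g$. Elsewhere we group it with $\hat f$ and use $\delta_\beta(\xi)=\delta_{\beta'}(k-\xi)$. The Cauchy--Schwarz inequality gives
\[
|(f,Gg)_k|^2\le C\frac{\rho^2}{\tau^2}\big(\|f\|^2Q_\omega(g)+\|g\|^2Q_\omega(f)\big).
\]
Insert this in \eqref{eq:exp}, and use $\|q\|,\|q'\|\le R$ and $\tau^{-3}\le(\rho/\tau)^2\rho^{-3}$.
\end{proof}

For a single experiment, $Q_\omega$ can be much larger than its average. The use of averaging over $\zeta$ to improve CGO estimates is due to Haberman and Tataru \cite{HT}.

\begin{lem}\label{lem:avg}
For every $f\in L^2$ we have $\int Q_\omega(f)\,d\omega\le C\|f\|^2$.
\end{lem}

\begin{proof}
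Fix $\xi\ne0$. The construction commutes with rotations, so for given $|k|$ the vector $\beta$ is uniform on the unit sphere. Thus $b=|\xi+\tau\beta|$ has density $b/(2\tau|\xi|)$ on its range. Separating $b\le2\tau$ from $b>2\tau$, the mean of $(1+\delta_\beta(\xi))^{-2}$ is at most $2/|\xi|+\tau^{-2}$. The same holds for $\beta'$. Only $|k|\le\min(\rho,2|\xi|)$ contributes to $a_\omega(\xi)$, so
\[
\int a_\omega(\xi)\,d\omega\le C\rho^{-2}\min(\rho,|\xi|)^3\big(|\xi|^{-1}+\tau^{-2}\big)\le C.\qedhere
\]
\end{proof}

In particular, the right side of \eqref{eq:w} has integral at most $CJ$. Consequently
\begin{equation}\label{eq:coh}
\frac{\Psi(k)}{w(\omega)}\le CJ,\qquad\frac1{w(\omega)}\int a_\omega\Psi\db\xi\le CJ,\qquad\frac1{w(\omega)}\le C\rho^3 .
\end{equation}
None of these constants depends on $\rho$ or $\tau$.

\subsection{Proof of Theorem \ref{thm:1}}

We use the following case of \cite[Theorem 1.1]{BDJR}.

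\begin{lem}\label{lem:rip}
Let $X_1,\dots,X_m$ be independent copies of a random vector $X\in\C^N$ with $\|X\|_\infty^2\le\kappa$, where $\kappa\ge1$. Let $T$ be the set of real $s'$-sparse unit vectors and let $\epsilon>0$. If $m\ge C_\epsilon\,\kappa s'\log^2(2\kappa s')\log N$, then with probability at least $1-N^{-5}$,
\[
\sup_{v\in T}\Big|\frac1m\sum_l|\langle X_l,v\rangle|^2-\E|\langle X,v\rangle|^2\Big|\le\epsilon\Big(1+\sup_{v\in T}\E|\langle X,v\rangle|^2\Big).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:1}]
\emph{The linear part.} For $f\in\W$ and $|z|\le1/n$, shifting along one axis at a time gives $\|f(\cdot+z)-f\|^2\le Cn|z|\,\|f\|^2$. The average of $|e^{i\xi\cdot z}-1|^2$ over $|z|=1/\rho$ is bounded below when $|\xi|\ge\rho$. Hence $\int_{|\xi|>\rho}|\hat f|^2\db\xi\le C(n/\rho)\|f\|^2$. We fix $C_1$ so that
\begin{equation}\label{eq:bal}
\tfrac{15}{16}\|f\|^2\le\int|\hat f(k)|^2d\omega\le\|f\|^2\qquad(f\in\W).
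\end{equation}
Apply Lemma \ref{lem:rip} to $X=(\hat\psi_\lambda(k)/\sqrt{w(\omega)})_\lambda$ with $\epsilon=1/32$. By \eqref{eq:coh} we may take $\kappa=CJ$. With probability at least $1-N^{-5}$,
\begin{equation}\label{eq:RIP}
\tfrac78\|f\|^2\le\|\F f\|^2\le\tfrac98\|f\|^2\qquad\text{for all $3s$-sparse }f.
\end{equation}

\emph{The nonlinear part.} We claim that, with probability at least $1-N^{-3}$,
\begin{equation}\label{eq:QRIP}
\frac1m\sum_l\frac{Q_{\omega_l}(f)}{w(\omega_l)}\le C\|f\|^2\qquad\text{for all $2Js$-sparse }f.
\end{equation}
To reduce this to Lemma \ref{lem:rip} we introduce an auxiliary frequency. Given $\omega$, put $I_\omega=\int a_\omega\Psi\db\xi$, draw $\xi$ from the probability measure $I_\omega^{-1}a_\omega\Psi\db\xi$, and set
\[
X=\left(\frac{I_\omega}{w(\omega)\Psi(\xi)}\right)^{1/2}\big(\hat\psi_\lambda(\xi)\big)_\lambda .
\]
Then $\|X\|_\infty^2\le CJ$ by \eqref{eq:coh}. If $f$ has coefficient vector $v$, then
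\[
\E\big[|\langle X,v\rangle|^2\,\big|\,\omega\big]=Q_\omega(f)/w(\omega),
\]
so $\E|\langle X,v\rangle|^2\le C\|f\|^2$ by Lemma \ref{lem:avg}.

Let $Y$ be the supremum of $m^{-1}\sum_l|\langle X_l,v\rangle|^2$ over $2Js$-sparse unit vectors. Lemma \ref{lem:rip} gives $\Pr(Y>C)\le N^{-5}$, and always $Y\le CJN\le CN^2$. By Markov's inequality, $\Pr(Y>C\mid\omega_1,\dots,\omega_m)\le N^{-2}$ outside an event of probability $N^{-3}$. Outside that event, $\E[Y\mid\omega_1,\dots,\omega_m]\le C$. This conditional expectation dominates the left side of \eqref{eq:QRIP} for every $2Js$-sparse unit $f$, which proves the claim.

Now sum Lemma \ref{lem:rem} over the experiments, using \eqref{eq:QRIP} and the last bound in \eqref{eq:coh}. For all $Js$-sparse $q,q'\in\B\cap\W$,
\begin{equation}\label{eq:small}
\|\NL(q)-\NL(q')\|\le C\frac\rho\tau\|q-q'\|\le\frac1{10}\|q-q'\|,
\end{equation}
provided $C_2$ is large enough. By Lemmas \ref{lem:rem} and \ref{lem:avg}, we may also choose $C_2$ so that
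\begin{equation}\label{eq:mean}
\left(\int\big|t_\omega(q)-t_\omega(q')-\hat q(k)+\hat q'(k)\big|^2d\omega\right)^{1/2}\le\frac1{10}\|q-q'\|\qquad(q,q'\in\B).
\end{equation}

\emph{The iteration.} We follow \cite{BD} and, as in \cite{B}, count the linearisation error as noise. Let $z$ be the argument of $H_s$ in \eqref{eq:iht}, so that
\[
z-q=(I-\F^*\F)(q^j-q)+\F^*\big(\NL(q)-\NL([q^j])+\e\big).
\]
Let $P$ project onto the span of the at most $3s$ basis functions that occur in $q$, $q^j$ or $q^{j+1}$. Then $q^{j+1}$ is a best $s$-term approximation of $Pz$, so $\|q^{j+1}-q\|\le2\|P(z-q)\|$.

By \eqref{eq:RIP}, $\|P(I-\F^*\F)P\|\le1/8$ and $\|P\F^*\|\le1.1$. The function $[q^j]$ is $Js$-sparse and $\|q-[q^j]\|\le\|q-q^j\|$. Thus \eqref{eq:small} gives
\[
\|q^{j+1}-q\|\le2\Big(\frac18+\frac{1.1}{10}\Big)\|q^j-q\|+2.2\|\e\|\le\frac12\|q^j-q\|+2.2\|\e\| .
\]
Iterating this bound proves the theorem.
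\end{proof}

\subsection{Proofs of Corollaries \ref{cor:comp} and \ref{cor:stab}}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
Let $q_\A$ attain the minimum. By \eqref{eq:mean} and Plancherel's theorem,
\[
\E\|\PH(q)-\PH(q_\A)\|^2=\int|t_\omega(q)-t_\omega(q_\A)|^2d\omega\le1.1^2\|q-q_\A\|^2 .
\]
So $\|\PH(q)-\PH(q_\A)\|\le1.1\,\eta^{-1/2}\|q-q_\A\|$ with probability at least $1-\eta$. Apply Theorem \ref{thm:1} to $q_\A$ with noise $\e+\PH(q)-\PH(q_\A)$, and use the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
By \eqref{eq:bal} and \eqref{eq:mean}, $\|q-q'\|^2\le4\int|t_\omega(q)-t_\omega(q')|^2d\omega$. Let $u=e^{\zeta\cdot x}\mu$ and $v=e^{\zeta'\cdot x}\mu'$. On $\{|x|<2\}$ we have $v=e^{\zeta'\cdot x}-E(-\,\cdot)*(q'v)$. Hence $u$ and $v$ solve the equations with potentials $q$ and $q'$ on that ball, and their $L^2$ norms there are at most $Ce^{2\tau}$. Interior regularity gives the same bound in $H^1(\Omega)$. By \eqref{eq:diff} and Green's formula,
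\[
|t_\omega(q)-t_\omega(q')|=\Big|\int(q-q')uv\Big|=|(\Lambda_q-\Lambda_{q'})(u,v)|\le Ce^{4\tau}\|\Lambda_q-\Lambda_{q'}\| .
\]
Since $\int d\omega\le CN$ and $\tau\le CN^{1/3}$, the result follows.
\end{proof}

\section{Compressed Sensing with Prescribed Boundary Voltages}

The condition \eqref{eq:bc} does not depend on $q$, but it is non-local, and the voltage it produces does depend on $q$. We now prescribe the voltages themselves. We consider two energy forms on $H^1(\Omega)$, each with an unknown coefficient $x\in\W$:
\[
\begin{array}{lll}
\text{potentials:}&a_x(u,v)=\int_\Omega\nabla u\cdot\nabla v+xuv,&0\le x\le R,\\[1mm]
\text{conductivities:}&a_x(u,v)=\int_\Omega(1+x)\nabla u\cdot\nabla v,&1/R\le1+x\le R.
\end{array}
\]
Let $\X$ be the set of $s$-sparse $x$ that satisfy the stated bounds. Let $u^x_f$ be the solution with boundary value $f$. Then $\Lambda_x(f,g)=a_x(u_f^x,v)$ for any extension $v$ of $g$, and so
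\begin{equation}\label{eq:aless}
(\Lambda_x-\Lambda_{x'})(f,g)=(a_x-a_{x'})(u^x_f,u^{x'}_g).
\end{equation}
Let $L\ge3$ be a stability constant for complete data, that is,
\begin{equation}\label{eq:L}
\|x-x'\|\le L\|\Lambda_x-\Lambda_{x'}\|\qquad(x,x'\in\X).
\end{equation}
For potentials, Corollary \ref{cor:stab} allows $L=\exp(CN^{1/3})$. For conductivities, the existence of a finite $L$ is the theorem of Alessandrini and Vessella \cite{AV}, applied to the partition formed by the voxels and $\Omega\setminus K$.

Let $Y_{\ell j}$ be the real spherical harmonics of degree $\ell$, orthonormal in $H^{1/2}(\partial\Omega)$. A \emph{random voltage} is $\sum_{\ell,j}(1+\ell)^{-2}\gamma_{\ell j}Y_{\ell j}$, with independent standard normal $\gamma_{\ell j}$. Its expected squared norm is finite. We draw independent random voltages $f_l,g_l$ and observe
\[
y_l(x)=\Lambda_x(f_l,g_l),\qquad l=1,\dots,m .
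\]
Each observation is one weighted integral of the current produced by one voltage.

\subsection{Stability Bound}

\begin{thm}\label{thm:2}
Let $m\ge2s+1$ and $\eta\in(0,1)$. For potentials and for conductivities, with probability at least $1-\eta$, all $x,x'\in\X$ satisfy
\[
\|x-x'\|\le L\left(\frac{Nm\log L}{\eta}\right)^{Cm/(m-2s)}\max_{l\le m}|y_l(x)-y_l(x')| .
\]
\end{thm}

For $m=3s$ the exponent is a constant. In particular, with probability at least $1-\exp(-N^{1/3})$, these $3s$ numbers determine every potential in $\X$ with stability constant $\exp(CN^{1/3})$.

\subsection{Proof of the Stability Bound}

We again split the observation map into a tractable part and a remainder with a small Lipschitz constant. The tractable part is now a polynomial, whose degree is logarithmic in $L$. For a bounded bilinear form $M$, put $|M|_2^2=\E\,M(f,g)^2$, where $f,g$ are independent random voltages. Note that $|M|_2\le C\|M\|$.

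\begin{lem}\label{lem:poly}
(a) All $x,x'\in\X$ satisfy $\|x-x'\|\le L_1|\Lambda_x-\Lambda_{x'}|_2$, where $L_1=CL\log^4(NL)$.

(b) There is $\theta=\theta(R)<1$ such that, for each $D\ge1$, some form-valued polynomial $P_D$ on $\W$ of degree at most $D$ makes $x\mapsto\Lambda_x-P_D(x)$ Lipschitz on $\X$ with constant $C\sqrt N\theta^D$.
\end{lem}

\begin{proof}
We use $\|x\|_\infty\le\sqrt N\|x\|$ for $x\in\W$.

(a) Suppose that $f$ contains only harmonics of degree greater than $\ell$. Since $K$ lies in the ball of radius $\sqrt3/2<0.9$, the harmonic extension satisfies $\|u_f^0\|_{H^1(K)}\le C\,0.9^\ell\|f\|$. For $\varphi\in H^1_0(\Omega)$,
\[
a_x(u^x_f-u^0_f,\varphi)=(a_0-a_x)(u_f^0,\varphi),
\]
and the right side involves only $K$. By coercivity, $u^x_f$ obeys the same bound on $K$. On harmonics of degree at most $\ell$, the norm of a form $M$ is at most $(1+\ell)^4|M|_2$. With \eqref{eq:aless}, this gives
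\[
\|\Lambda_x-\Lambda_{x'}\|\le(1+\ell)^4|\Lambda_x-\Lambda_{x'}|_2+C\sqrt N\,0.9^\ell\|x-x'\| .
\]
Take $\ell=\lceil C\log(NL)\rceil$ and use \eqref{eq:L}.

(b) Let $a_*$ be the energy form in which the potential, or the conductivity, equals $R$ throughout $\Omega$. On $H_0^1$ we have $c\,a_*\le a_x\le a_*$ for $x\in\X$, with some $c\le1/2$. Define $S_x:H^1\to H^1_0$ by
\[
a_*(S_xu,\varphi)=(a_*-a_x)(u,\varphi)\qquad(\varphi\in H_0^1).
\]
This operator is affine in $x$, and $\|S_x-S_{x'}\|\le C\|x-x'\|_\infty$. For $x\in\X$, its restriction to $(H_0^1,a_*)$ has norm at most $1-c$, so $\|S_x^j\|\le C(1-c)^j$ on $H^1$.

If $u_f^*$ is the solution for $a_*$, then $u^x_f=u_f^*+S_xu^x_f$. Therefore
\[
\Lambda_x(f,g)=\sum_{j\ge0}a_x(S_x^ju_f^*,u_g^*).
\]
The $j$th term has degree at most $j+1$. By telescoping, its Lipschitz constant on $\X$ is at most $C\sqrt N(j+1)(1-c)^j$. Let $P_D$ be the sum over $j<D$.
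\end{proof}

We need two published facts. First, the Carbery--Wright inequality \cite{CW} for Gaussian polynomials of degree two gives
\begin{equation}\label{eq:cw}
\Pr\big(|M(f,g)|\le\epsilon|M|_2\big)\le C\sqrt\epsilon\qquad(M\ne0).
\end{equation}
Its constant does not depend on the dimension, so it applies to our series by truncation. Second, $T$ real polynomials of degree at most $D$ in $v\le T$ variables have at most $(8eDT/v)^v$ sign patterns in $\{-,0,+\}^T$. This is Warren's theorem in the form given in \cite{GJ}. We combine these facts by the double sampling argument for $\epsilon$-nets \cite{HW,KPW}. For related results on random projections of polynomial images, see \cite{ZK}.

\begin{proof}[Proof of Theorem \ref{thm:2}]
By continuity we may replace $\X$ by a countable dense subset. Put
\[
Z=\frac{Nm\log L}\eta,\qquad b=\frac m{m-2s}\in[1,m],\qquad p=Z^{-Ab},
\]
where $A\ge1$ is a constant chosen below. Take $\epsilon=cp^2$, so that the right side of \eqref{eq:cw} is at most $p$.

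With probability at least $1-\eta/2$, we have $\|f_l\|\|g_l\|\le Cm/\eta$ for all $l$. Write $M_{x,x'}=P_D(x)-P_D(x')$. By Lemma \ref{lem:poly} we can choose
\[
D\le C(\log L+Ab\log Z)\le CAZ^2
\]
so that $|M_{x,x'}|_2\ge\|x-x'\|/(2L_1)$ and, on this event,
\begin{equation}\label{eq:approx}
|y_l(x)-y_l(x')-M_{x,x'}(f_l,g_l)|\le\frac{\epsilon}{4L_1}\|x-x'\|\qquad\text{for all }l,x,x'.
\end{equation}

For $x\ne x'$, let
\[
U_{x,x'}=\Big\{(f,g):\ M_{x,x'}(f,g)^2\le\frac{\epsilon^2}{4L_1^2}\|x-x'\|^2\Big\}.
\]
Each of these sets has probability at most $p$. Fix $(f,g)$, and fix two sets of $s$ indices that contain the supports of $x$ and $x'$. Membership in $U_{x,x'}$ is then a polynomial inequality of degree at most $2D$ in $2s$ variables. On any $T=m+\lceil m/p\rceil$ points, the sets $U_{x,x'}$ therefore cut out at most $(CNDm/p)^{2s}$ subsets.

Let $\mathcal E$ be the event that some $U_{x,x'}$ contains all $m$ pairs $(f_l,g_l)$. Draw $\lceil m/p\rceil$ further independent pairs. On $\mathcal E$, fix such a set. By Markov's inequality, with conditional probability at least $1/2$ it contains at most $4m$ of the new pairs. In that case one of the subsets counted above has at most $5m$ elements and contains the first $m$ points. The $T$ points are exchangeable. Under a random ordering, a given subset of size at most $5m$ contains the first $m$ points with probability at most $(5m/T)^m\le(5p)^m$. Hence
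\[
\Pr(\mathcal E)\le2\Big(\frac{CNDm}p\Big)^{2s}(5p)^m\le(CAZ^3)^mp^{m-2s}=(CAZ^{3-A})^m\le\frac\eta2
\]
when $A$ is large enough.

Outside $\mathcal E$, each pair $x\ne x'$ has an index $l$ with $(f_l,g_l)\notin U_{x,x'}$. By \eqref{eq:approx},
\[
|y_l(x)-y_l(x')|\ge\frac\epsilon{4L_1}\|x-x'\| .
\]
Finally, $4L_1/\epsilon\le LZ^{Cb}$.
\end{proof}

\subsection{How Far Can These Results Be Improved?}

Neither the exponent $1/3$ nor the count $2s+1$ leaves much room.

\begin{lem}\label{lem:lower}
(a) For potentials, if $N$ is large and $s\ge N^{1/3}$, then every $L$ in \eqref{eq:L} satisfies $L\ge\exp(cN^{1/3})$.

(b) For conductivities, if $2s\le N$, then fewer than $2s$ bounded real linear functionals of $\Lambda_x$ cannot give Lipschitz stability on $\X$.
\end{lem}

\begin{proof}
(a) Let $V_0,\dots,V_\ell$ be consecutive voxels along the first axis, where $\ell=\lfloor c_0n\rfloor$, and let
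\[
h=\sum_{i=0}^\ell(-1)^i\binom\ell i1_{V_i}.
\]
These voxels lie in at most $\ell+2\log_2n$ larger dyadic cubes. For small $c_0$ and large $n$, the positive and negative parts $h_\pm$ are therefore $n$-sparse in both bases. Apply \eqref{eq:L} to $\epsilon h_+$ and $\epsilon h_-$ and let $\epsilon\to0$. By \eqref{eq:aless},
\[
N^{-1/2}\le\|h\|\le L\sup\Big|\int huv\Big|,
\]
where $u,v$ range over harmonic functions with boundary values of norm one. Interior estimates give $|\partial_1^\ell(uv)|\le C^{\ell+1}\ell!$ on $K$. Up to sign, $\int huv$ is the integral over $V_0$ of the $\ell$th difference of $uv$ with step $1/n$. Its modulus is thus at most $CN^{-1}(C\ell/n)^\ell$. Choose $c_0$ with $Cc_0\le1/e$.

(b) The derivative of the measurements at $x=0$ annihilates some non-zero $2s$-sparse $h$. Write $h=h_1-h_2$ with $h_1,h_2$ both $s$-sparse. For small $\epsilon$, the points $\epsilon h_1$ and $\epsilon h_2$ lie in $\X$ at distance $\epsilon\|h\|$, and their measurements differ by $o(\epsilon)$.
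\end{proof}

The wavenumber in Theorem \ref{thm:1} also has the natural order. A basis function at the finest scale has $|\hat\psi_\lambda|\le CN^{-1/2}$. The frequencies $|k|\le2\tau$ seen by the linearised scattering problem therefore carry at most a fraction $C\tau^3/N$ of its energy.

Some questions remain. For scattering, Theorem \ref{thm:1} combines standard experiments with a fast algorithm. For the boundary problem, the algorithm needs CGO data, as does that of \cite{AS1}, while Theorem \ref{thm:2} uses prescribed voltages but supplies no fast algorithm. We do not know whether both can be had at once from so few measurements. We also do not claim that the logarithms in \eqref{eq:m}, or the stability constants for $s<N^{1/3}$, are optimal. The proof of Theorem \ref{thm:1} is specific to three dimensions, where the error $\tau^{-3/2}$ in \eqref{eq:exp} has exactly the size $N^{-1/2}$ of a typical Fourier coefficient.

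\section{Conclusions}

Compressed Sensing extends to the nonlinear Gel'fand--Calder\'on and inverse scattering problems. Suitable random experiments make the linear part of the data a restricted isometry and the nonlinear part a contraction on sparse potentials. IHT then converges globally from a number of measurements that is linear in the sparsity up to logarithms, at a frequency comparable to the resolution.

With a polynomial in place of the linearisation, the same splitting handles prescribed voltages and discontinuous conductivities. Although these problems are exponentially ill-conditioned, $3s$ scalar measurements retain nearly all the stability of the complete boundary data.

\end{document}
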